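\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Lb}{\overline{\Lambda}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\ii}{\sqrt{-1}}

\title{Eigenvalue Multiplicities in the Large Spin Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Laplacian of a graph vector bundle with faithful $\mathrm{SU}_2(\C)$ holonomy has eigenvalues of bounded multiplicity as the spin $p$ tends to infinity. For fibres $H^{(0,0)}(N,L^p)$ over a complex manifold of dimension $n$, we obtain the sharp bound $O(p^{n-1})$. The same method bounds all eigenvalue multiplicities of a Hecke operator, at any fixed level, independently of the weight. For the Lubotzky-Phillips-Sarnak operator on the sphere attached to a prime congruent to $5$ modulo $8$, we show that all degeneracy within a space of spherical harmonics is caused by the octahedral group.
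\end{abstract}

\section{Introduction}

\subsection{Background}

In \cite{Ma}, Ma attaches to a connection on a regular graph a series of unitary vector bundles $F_p$, indexed by a spin parameter $p$. As $p\to\infty$, the eigenvalues of their Laplacians follow the Kesten-McKay law, and most eigensections become equidistributed. This extends results of Gamburd-Jakobson-Sarnak \cite{GJS} and Brooks-Le Masson-Lindenstrauss \cite{BLL} on averaging operators on the sphere. In \cite[\S\,13.2]{Ma}, it is asked whether \emph{all} eigensections equidistribute, in particular for the Ramanujan vector bundles of Lubotzky-Phillips-Sarnak \cite{LPS1,LPS2}.

This question of quantum unique ergodicity (QUE) concerns an arbitrary eigenbasis, and its first obstacle is multiplicity. For an $\mathrm{SU}_2(\C)$ connection, the Kesten-McKay law shows only that an eigenspace has dimension $o(p)$. In arithmetic situations, the trace formula improves this by a logarithm. Quantum cat maps show that a chaotic system can have eigenspaces that large, and they were used in \cite{FND} to build eigenstates which do not equidistribute. For graph vector bundles, the numerical study \cite{GJS} suggests that there is almost no degeneracy. Bounded multiplicity is also conjectured for the Laplacian of arithmetic hyperbolic surfaces, see \cite{Sa}, and for Hecke operators of level one it is a consequence of the usual form of Maeda's conjecture \cite{HM}.

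In this paper, we prove that \emph{the multiplicities are bounded} in the large spin limit. No arithmetic, Diophantine, or spectral gap assumption is made on the connection.

\subsection{Geometric setup}

We work in the framework of \cite{Ma}, with the base graph fixed.

\subsubsection{Complex geometry}

Let $N$ be a compact connected complex manifold of dimension $n\geqslant1$, and let $(L,h^L)$ be a positive Hermitian holomorphic line bundle on $N$. Put
\begin{equation}
H_p=H^{(0,0)}(N,L^p).
\end{equation}
For large $p$, the dimension of $H_p$ is a polynomial in $p$ of degree $n$. An automorphism $g$ of the pair $(N,L)$ acts on $H_p$ by $(gu)(z)=g\,u(g^{-1}z)$.

\subsubsection{Graph vector bundles}

Let $X=\Gamma\backslash\mathbb{T}_d$ be a finite connected $d$-regular graph, where $d\geqslant3$, $\mathbb{T}_d$ is the $d$-regular tree, and $\Gamma=\pi_1(X)$ is a free group. Loops and multiple edges are allowed. A connection is given, up to gauge equivalence, by an action $\rho$ of $\Gamma$ on $(N,L)$ by holomorphic isometries. The sections and the Laplacian of the associated bundle $F_p$ are
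\begin{equation}\label{lap}
\begin{split}
C^\infty(X,F_p)&=\{u\colon\mathbb{T}_d\to H_p\mid u(\gamma y)=\rho(\gamma)u(y)\text{ for all }\gamma\in\Gamma\},\\
(\Delta^{F_p}u)(y)&=\sum_{y'\sim y}u(y').
\end{split}
\end{equation}
We write $\mult_p(\lambda)=\dim\ker(\Delta^{F_p}-\lambda)$.

\subsubsection{The assumption}

As in \cite{Ma}, \textbf{[FREE]} means that every $\gamma\neq1$ in $\Gamma$ acts nontrivially on $N$. The basic example is
\begin{equation}\label{su2}
(N,L,H_p)=\big(\mathbb{CP}^1,\mathcal{O}(1),\mathrm{Sym}^p(\C^2)\big),\quad\rho\colon\Gamma\to\mathrm{SU}_2(\C),
\end{equation}
where \textbf{[FREE]} says that $\rho$ is injective. If $X$ has a single vertex, then $\Delta^{F_p}$ is the averaging operator $\sum_i(g_i+g_i^{-1})$ on $\mathrm{Sym}^p(\C^2)$.

\subsection{Main results}

\subsubsection{Bounded multiplicity}

\begin{theo}\label{tA}
Assume \textbf{[FREE]}. There is $C>0$ such that for all $p\geqslant1$ and all $\lambda\in\R$,
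\begin{equation}\label{main}
\mult_p(\lambda)\leqslant Cp^{n-1}.
\end{equation}
In particular, in the setting of \eqref{su2}, the multiplicities of all eigenvalues of all the operators $\Delta^{F_p}$ are bounded by a single constant.
\end{theo}

The proof is completed in \S\,\ref{s5}. The exponent is sharp for every $n$. Indeed, let $\Gamma$ act on the first factor of $(\mathbb{CP}^1\times\mathbb{CP}^{n-1},\mathcal{O}(1,1))$. Then every eigenvalue has multiplicity at least $\binom{p+n-1}{n-1}$.

When $n=1$, every eigensection is a combination of at most $C$ members of any given eigenbasis. Hence QUE for all eigenbases follows once one controls, in a single convenient basis, the matrix elements between eigensections with equal eigenvalues. We do not prove QUE itself.

\subsubsection{Hecke operators}

The method is not limited to unitary representations. Applied to the cohomology of the modular group, it gives the following result.

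\begin{theo}\label{tB}
Let $M\geqslant1$, and let $p_0$ be a prime not dividing $M$. There is $C=C(M,p_0)$ such that, for every weight $k\geqslant2$, every eigenspace of the Hecke operator $T_{p_0}$ on $S_k(\Gamma_1(M))$ has dimension at most $C$.
\end{theo}

This is proved in \S\,\ref{s6}. It replaces the bound $O(k/\log k)$ of Murty-Sinha \cite{MS}. Galois conjugate newforms are linearly independent, so it follows that $[\Q(f):\Q(a_{p_0}(f))]\leqslant C$ for every newform $f$ of level $M$ and weight at least $2$.

\subsection{Ramanujan vector bundles}

Let $p_0\equiv1\bmod4$ be a prime, and consider the set of $p_0+1$ integral quaternions
\begin{equation}\label{A}
A(p_0)=\big\{a=a_0+2b\mid a_0>0\text{ odd},\ b\in\Z^3,\ a_0^2+4|b|^2=p_0\big\},
\end{equation}
where $\Z^3$ is viewed inside the pure quaternions. Conjugation by $a$ is a rotation $R_a$ of $\R^3$. By \cite{LPS1,LPS2}, these rotations are the generators of a free group together with their inverses. The Ramanujan vector bundles $F_{(p_0,p_1),p}$ of \cite{Ma} are obtained from the congruence subgroups of this group. Thus Theorem \ref{tA} applies to them for each fixed pair $(p_0,p_1)$.

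On the graph with one vertex, and for $p=2l$, the Laplacian is the operator
\begin{equation}
\mathsf{T}_{p_0}=\sum_{a\in A(p_0)}R_a
\end{equation}
acting on the space $\mathcal{H}_l$ of spherical harmonics of degree $l$. It commutes with the octahedral group $\mathfrak{O}=\mathrm{SO}_3(\Z)\cong\mathfrak{S}_4$, which forces some degeneracy. For half of the primes $p_0$, we show that there is no other.

\begin{theo}\label{tC}
Let $p_0\equiv5\bmod8$. For every $l\in\N$, every eigenspace of $\mathsf{T}_{p_0}$ on $\mathcal{H}_l$ is an irreducible representation of $\mathfrak{O}$. In particular, its dimension is at most $3$.
\end{theo}

The case $p_0=5$ is the sum of the six rotations by $\pm\arccos(-3/5)$ about the coordinate axes.

\begin{coro}\label{cD}
Let $p_0\equiv5\bmod8$.
\begin{enumerate}
\item Every eigenfunction of $\mathsf{T}_{p_0}$ in $\mathcal{H}_l$ is an eigenfunction of $\mathsf{T}_{p_0'}$ for all primes $p_0'\equiv1\bmod4$.
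\item For every even $k\geqslant4$, the spectrum of $T_{p_0}$ on $S_k^{\mathrm{new}}(\Gamma_0(2))$ is simple.
\end{enumerate}
\end{coro}

Both statements are proved in \S\,\ref{s7}. By the first, the eigenfunctions of the single operator $\mathsf{T}_{p_0}$, studied in \cite{BLL}, are automatically joint Hecke eigenfunctions, which are the subject of the QUE conjecture of B\"ocherer-Sarnak-Schulze-Pillot \cite{BSS}.

\subsection{A non-archimedean Cauchy problem}

The dimension of an eigenspace is an algebraic quantity, so we may replace $\C$ by $\Qb_q$ for an auxiliary prime $q$. After passing to a finite cover of $X$, every holonomy is $q$-adically close to the identity. By Taylor's formula, it acts on $H_p$ as a differential operator of infinite order whose coefficients decay geometrically, uniformly in $p$.

Elimination in an Iwasawa algebra turns the eigenvalue equation into one scalar equation of this type. It has a dominant term, whose order is bounded independently of both $p$ and $\lambda$. A solution with zero Cauchy data up to that order, at a generic point, must vanish. The Cauchy data are $O(p^{n-1})$ numbers, and this gives \eqref{main}. The only spectral input is the absence of atoms in the Kesten-McKay distribution.

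For Theorem \ref{tC}, we take $q=2$ and compute the dominant term. It has order four, and it is tridiagonal in two different bases.

\subsection{Related works}

\subsubsection{Spectral distribution}

The large spin Kesten-McKay law is due to \cite{GJS,BLL} on the sphere and to \cite{Ma} in general. For Hecke operators, the corresponding law is due to Serre \cite{Se}, and \cite{MS} makes it effective. Calegari-Sardari \cite{CS} treat the eigenvalue zero of a Hecke operator by means of Galois representations.

\subsubsection{Iwasawa algebras}

The closest earlier work is that of Fu \cite{Fu}. It bounds the multiplicity of $\mathrm{Sym}^p$ in a torsion Iwasawa module, and deduces sharp bounds for Bianchi modular forms. Guerrero S\'anchez-Souza \cite{GS} extend this to arbitrary finitely generated subgroups of products of $\mathrm{SL}_2(\C)$. In the setting of \eqref{su2}, their results give a bound $\mult_p(\lambda)\leqslant C(\lambda)$ for each \emph{fixed} $\lambda$. The eigenvalues of $\Delta^{F_p}$ move with $p$, so such a bound does not control the largest multiplicity. Uniformity in $\lambda$ is the point of Theorems \ref{tA} and \ref{tB}.

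We borrow several ideas from this literature. The passage to a uniform pro-$q$ group and to its division ring of fractions is used in \cite{FL,GS}. The compactness of the set of weights $p\in\Z_q$ is used in \cite{Fu}. Lemma \ref{nonzero} below is a geometric counterpart of the faithfulness theorem of Ardakov-Wadsley \cite{AW}, with a different proof. Embedding a finitely generated field into $\Q_q$ in order to bound a number of solutions goes back to the Skolem-Mahler-Lech theorem \cite{Le}.

\subsubsection{Crystal fields}

The fourth order operator in \S\,\ref{s7} is the Hamiltonian of a spin in a cubic crystal field. Its band structure is classical, see for instance \cite{LLW}.

\subsection{Organization of the paper}

The $q$-adic model is built in \S\,\ref{s2}. Scalar equations are treated in \S\,\ref{s3}, and systems in \S\,\ref{s4}. Theorems \ref{tA}, \ref{tB}, and \ref{tC} are proved in \S\S\,\ref{s5}, \ref{s6}, and \ref{s7} respectively, and \S\,\ref{s7} is independent of the preceding sections. In \S\,\ref{s8}, we compare with the large scale limit and list some questions.

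\section{A \texorpdfstring{$q$}{q}-adic Model}\label{s2}

This section transports the geometric data to a $q$-adic field. We fix the complex data in \S\,\ref{s2.1}, change the base field in \S\,\ref{s2.2}, choose coordinates in \S\,\ref{s2.3}, and recall Iwasawa algebras in \S\,\ref{s2.4}. The metric $h^L$ plays no role until \S\,\ref{s5}.

Our reference for $q$-adic analytic groups is \cite{DDMS}.

\subsection{The automorphism group}\label{s2.1}

Fix $e\geqslant1$ such that $L^e$ and $L^{e+1}$ are very ample. The automorphisms of $(N,L)$ are the graded automorphisms of the finitely generated ring $\bigoplus_pH_p$. They form a linear algebraic group, which acts algebraically on $L$. Let
\begin{equation}
\mathbf{G}=\{g\in\mathrm{Aut}(N,L)\mid\det(g|_{H_e})=1\},
\end{equation}
and fix an embedding $\mathbf{G}\subseteq\mathrm{GL}_D$. An automorphism that is trivial on $N$ is a scalar $c$, and acts on $H_p$ by $c^p$. Therefore the kernel of $\mathbf{G}\to\mathrm{Aut}(N)$ is finite.

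Throughout \S\S\,\ref{s2}--\ref{s4}, we fix a finitely generated subgroup $\Theta\subset\mathbf{G}(\C)$.

Choose $z_*\in N$ and sections $s_0,\dots,s_n\in H_e$, $t\in H_{e+1}$ such that $s_0t$ does not vanish at $z_*$ and the functions $x_i=s_i/s_0$ are local coordinates centered at $z_*$. The open set $U=\{s_0t\neq0\}$ is affine, and $\sigma=t/s_0$ trivializes $L$ over $U$. For $u\in H_p$, we call $u/\sigma^p\in\mathcal{O}(U)$ the \emph{local expression} of $u$.

\subsection{Change of the base field}\label{s2.2}

All these data are defined over a finitely generated field $k_0\subset\C$, which we take to contain the matrix entries of a finite symmetric generating set of $\Theta$. Cassels' theorem \cite{Ca} states that a finitely generated field of characteristic zero embeds into $\Q_q$ for infinitely many primes $q$, in such a way that finitely many prescribed nonzero elements become units. We fix such an embedding, with $q$ odd, for which $\Theta\subset\mathrm{GL}_D(\Z_q)$.

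The embedding extends to an isomorphism of fields $\C\cong\Qb_q$, which we use as an identification. From now on, $N$, $L$, $\mathbf{G}$, $U$, $z_*$ and the chosen sections are regarded as defined over $\Q_q$. For a field $K\supseteq\Q_q$, let $H_{p,K}$ be the space of sections of $L^p$ over $K$. Thus $H_p=H_{p,\Qb_q}$. We normalize the absolute value by $|q|=q^{-1}$.

Let $G$ be the closure of $\Theta$ in $\mathbf{G}(\Q_q)$. It is a compact $q$-adic analytic group, so it has arbitrarily small open uniform subgroups. These are torsion free \cite[Chapters 4, 8]{DDMS}.

\subsection{Local coordinates}\label{s2.3}

For a complete valued field $K$, let $K\langle x\rangle$ be the Tate algebra of power series in $x=(x_1,\dots,x_n)$ whose coefficients tend to zero. Its norm $\Vert\cdot\Vert$ is the largest absolute value of a coefficient.

By the inverse function theorem, $x$ has an analytic inverse near $z_*$. After multiplying $s_1,\dots,s_n$ by a power of $q$, this inverse is an open embedding $\psi\colon\Z_q^n\to U(\Q_q)$, and the finitely many generators of $\mathcal{O}(U)$ pull back to elements of $\Q_q\langle x\rangle$. Since $N$ is geometrically integral, we obtain for every complete field $K\supseteq\Q_q$ an injective homomorphism $\mathcal{O}(U)\otimes K\to K\langle x\rangle$. We view local expressions as power series in this way.

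\begin{lemma}\label{chart}
There are an open uniform subgroup $G_0\subseteq G$ and continuous maps $g\mapsto\varphi_g\in\Q_q\langle x\rangle^n$ and $g\mapsto j_g\in\Q_q\langle x\rangle$ on $G_0$ with the following properties.
\begin{enumerate}
\item We have $\Vert\varphi_g-x\Vert\leqslant q^{-2}$ and $\Vert j_g-1\Vert\leqslant q^{-2}$.
\item If $u\in H_{p,\Q_q}$ has local expression $f$, then $gu$ has local expression $j_g^p\cdot(f\circ\varphi_g)$.
\item The map $g\mapsto\varphi_g$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $gs_i/s_0$ and $gt/t$ lie in fixed finite dimensional subspaces of $\Q_q\langle x\rangle$ and depend continuously on $g$. For $g$ near $1$, the function $gs_0/s_0$ is close to $1$, hence invertible. We may then put
\begin{equation}
\varphi_g=\Big(\frac{gs_i}{gs_0}\Big)_{1\leqslant i\leqslant n},\quad j_g=\frac{g\sigma}{\sigma}=\frac{gt}{t}\cdot\frac{s_0}{gs_0}.
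\end{equation}
As $g\to1$, these tend to $x$ and $1$. Take for $G_0$ an open uniform subgroup so small that (1) holds and that the compact open set $\psi(\Z_q^n)$ is $G_0$-stable.

For $g\in G_0$ and $x\in\Z_q^n$, the point $g^{-1}\psi(x)$ has coordinates $\varphi_g(x)$, so it equals $\psi(\varphi_g(x))$. This proves the identity in (2) on $\Z_q^n$, and hence as an identity of power series.

If $\varphi_g=\varphi_{g'}$, then $g^{-1}$ and $g'^{-1}$ agree on the Zariski dense set $\psi(\Z_q^n)$. So $g'g^{-1}$ acts trivially on $N$ and has finite order. Since $G_0$ is torsion free, $g=g'$.
\end{proof}

We put
\begin{equation}\label{theta0}
\Theta_0=\Theta\cap G_0,
\end{equation}
a subgroup of finite index in $\Theta$.

\subsection{Iwasawa algebras}\label{s2.4}

For a finite extension $K/\Q_q$, let $\Lambda_K=\mathcal{O}_K[[G_0]]\otimes K$ be the convolution algebra of bounded $K$-valued measures on $G_0$. Put
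\begin{equation}
\Lambda=\Lambda_{\Q_q},\quad\Lb=\Lambda\otimes\Qb_q=\bigcup_K\Lambda_K.
\end{equation}
Then $\Lb$ contains $\C[\Theta_0]$. It acts on $H_p$ by $\mu u=\int gu\,d\mu(g)$, and this extends the action of the group ring.

We use Lazard's theorem that \emph{each $\Lambda_K$ is a left and right Noetherian domain}. It follows from the fact that $\mathbb{F}_q[[G_0]]$ has a complete filtration whose graded ring is a polynomial ring \cite[Theorem 7.24]{DDMS}. The same then holds over the residue field of $K$, and both properties lift to $\mathcal{O}_K[[G_0]]$.

\section{Measures as Differential Operators}\label{s3}

This section bounds the kernel of a single element of $\Lb$. We write it as a differential operator in \S\,\ref{s3.1}, and show in \S\,\ref{s3.2} that this operator is nonzero. Its dominant order is bounded in \S\,\ref{s3.3}, and \S\,\ref{s3.4} contains the uniqueness theorem. The outcome is the following statement.

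\begin{prop}\label{scalar}
Let $\mathcal{W}\subset\Lb$ be a finite dimensional subspace. There is $C>0$ such that for all nonzero $\mu\in\mathcal{W}$ and all $p\geqslant1$,
\begin{equation}
\dim\ker(\mu\colon H_p\to H_p)\leqslant Cp^{n-1}.
\end{equation}
\end{prop}

\subsection{Taylor expansion}\label{s3.1}

Let $\Omega$ be the completion of the rational function field $\Qb_q(\tau_1,\dots,\tau_n)$ for the Gauss norm. The point $\tau=(\tau_1,\dots,\tau_n)$ lies in the closed unit polydisc of $\Omega^n$. It is generic in the sense that
\begin{equation}\label{generic}
|a(\tau)|=\Vert a\Vert\quad\text{for }a\in K\langle x\rangle,\ [K:\Q_q]<\infty.
\end{equation}
For $f\in\Omega\langle x\rangle$ and $\alpha\in\N^n$, we have $|f(\tau)|\leqslant\Vert f\Vert$ and $\Vert\partial^\alpha f\Vert\leqslant|\alpha!|\,\Vert f\Vert\leqslant\Vert f\Vert$. We write $|\alpha|=\sum_i\alpha_i$ for multi-indices.

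By Lemma \ref{chart}(1), the binomial series defines $j_g^p$ for every $p\in\Z_q$. It has norm one and is continuous in $(g,p)$. For $\mu\in\Lambda_K$ and $p\in\Z_q$, Taylor's formula gives, for $f\in\Omega\langle x\rangle$,
\begin{equation}\label{D}
D_{\mu,p}f:=\int_{G_0}j_g^p\cdot(f\circ\varphi_g)\,d\mu(g)=\sum_{\alpha\in\N^n}a_\alpha(\mu,p)\,\partial^\alpha f,
\end{equation}
where
\begin{equation}
a_\alpha(\mu,p)=\frac{1}{\alpha!}\int_{G_0}j_g^p\,(\varphi_g-x)^\alpha\,d\mu(g)\in K\langle x\rangle.
\end{equation}
These coefficients are linear in $\mu$ and continuous in $p$. Since $|\alpha!|\geqslant q^{-|\alpha|}$,
\begin{equation}\label{decay}
\Vert a_\alpha(\mu,p)\Vert\leqslant q^{-|\alpha|}\Vert\mu\Vert,
\end{equation}
where $\Vert\mu\Vert$ is the norm of $\mu$ as a functional on continuous functions. For an integer $p\geqslant1$, Lemma \ref{chart}(2) says that $\mu$ acts on the local expressions of $H_{p,\Omega}$ by $D_{\mu,p}$.

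\subsection{Nonvanishing}\label{s3.2}

Kaplansky's version of the Stone-Weierstrass theorem \cite{Ka} reads as follows. If $Y$ is a compact totally disconnected Hausdorff space, then an $\Omega$-algebra of continuous functions $Y\to\Omega$ that contains the constants and separates points is uniformly dense.

\begin{lemma}\label{nonzero}
If $\mu\in\Lb$ is nonzero and $p\in\Z_q$, then $a_\alpha(\mu,p)\neq0$ for some $\alpha$.
\end{lemma}

\begin{proof}
Suppose that all the coefficients vanish. Evaluating \eqref{D} at $\tau$, we get
\begin{equation}
\int_{G_0}j_g(\tau)^p\,P(\varphi_g(\tau))\,d\mu(g)=0\quad\text{for all }P\in\Omega[x].
\end{equation}
By \eqref{generic} and Lemma \ref{chart}(3), the continuous map $g\mapsto\varphi_g(\tau)$ is injective. Hence the functions $g\mapsto P(\varphi_g(\tau))$ are dense in $C(G_0,\Omega)$. As $|j_g(\tau)^p|=1$, the measure $\mu$ annihilates all continuous functions, a contradiction.
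\end{proof}

\subsection{The dominant order}\label{s3.3}

Fix real numbers $R_1,\dots,R_n\in(1,q)$ such that $1,\log_qR_1,\dots,\log_qR_n$ are linearly independent over $\Q$, and put $R^\alpha=\prod_iR_i^{\alpha_i}$. Let $\mu\neq0$. The numbers $\Vert a_\alpha(\mu,p)\Vert R^\alpha$ tend to zero by \eqref{decay}. The nonzero ones are pairwise distinct, because the norms lie in $q^{\Q}$. By Lemma \ref{nonzero}, they attain their maximum at a unique index
\begin{equation}
\alpha(\mu,p)\in\N^n,
\end{equation}
which we call the \emph{dominant order}. It does not change when $\mu$ is multiplied by a nonzero scalar.

\begin{lemma}\label{order}
Let $\mathcal{W}\subset\Lb$ be a finite dimensional subspace. Then $|\alpha(\mu,p)|$ is bounded as $\mu$ ranges over $\mathcal{W}\setminus\{0\}$ and $p$ ranges over $\Z_q$.
\end{lemma}

\begin{proof}
Enlarging $\mathcal{W}$, we may assume that it has a basis $\mu_1,\dots,\mu_h\in\Lambda$ with $\Vert\mu_i\Vert\leqslant1$. It suffices to consider $\mu=\sum_ic_i\mu_i$ with $c_i\in\Qb_q$ and $\max_i|c_i|=1$.

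Fix $p\in\Z_q$. By Lemma \ref{nonzero}, the linear forms
\begin{equation}
\mu\mapsto\text{the coefficient of }x^\beta\text{ in }a_\alpha(\mu,p)
\end{equation}
separate the points of $\mathcal{W}$. So some $h$ of them have an invertible matrix in the basis $(\mu_i)$. By \eqref{decay}, the entries of this matrix lie in $\Z_q$, and they are continuous in $p$. Hence the same $h$ pairs $(\alpha,\beta)$ give a determinant of constant absolute value on a neighborhood of $p$.

Since $\Z_q$ is compact, there is $\delta>0$ such that for every $p$, one such determinant has absolute value at least $\delta$. Cramer's rule gives $\max_\alpha\Vert a_\alpha(\mu,p)\Vert\geqslant\delta$. Writing $\alpha_0=\alpha(\mu,p)$ and using \eqref{decay}, we obtain
\begin{equation}
\delta\leqslant\Vert a_{\alpha_0}(\mu,p)\Vert R^{\alpha_0}\leqslant\big(\max_iR_i/q\big)^{|\alpha_0|}.
\end{equation}
This bounds $|\alpha_0|$.
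\end{proof}

\subsection{Uniqueness for the Cauchy problem}\label{s3.4}

\begin{lemma}\label{cauchy}
Let $\mu\in\Lb$ be nonzero, $p\in\Z_q$, and $\alpha_0=\alpha(\mu,p)$. If $f\in\Omega\langle x\rangle$ is divisible by $(x-\tau)^{\alpha_0}$ and $D_{\mu,p}f=0$, then $f=0$.
\end{lemma}

\begin{proof}
Write $a_\alpha=a_\alpha(\mu,p)$ and $f_\beta=(\partial^\beta f)(\tau)$. Suppose that $f\neq0$. The numbers $f_\beta$ are bounded and not all zero, so
\begin{equation}
B=\max_\beta|f_\beta|R^{-\beta}
\end{equation}
exists and is positive. By the divisibility assumption, it is attained at an index of the form $\alpha_0+\beta$ with $\beta\in\N^n$. Apply $\partial^\beta$ to the equation $D_{\mu,p}f=0$ and evaluate at $\tau$. This gives
\begin{equation}\label{leibniz}
\sum_{\alpha\in\N^n}\sum_{\beta'\leqslant\beta}\binom{\beta}{\beta'}(\partial^{\beta-\beta'}a_\alpha)(\tau)\,f_{\alpha+\beta'}=0.
\end{equation}
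The term indexed by $(\alpha,\beta')$ has absolute value at most $B\Vert a_\alpha\Vert R^{\alpha+\beta'}$. For $(\alpha,\beta')=(\alpha_0,\beta)$, equality holds by \eqref{generic}. For every other pair, this upper bound is strictly smaller, by the definition of $\alpha_0$ and because $R_i>1$. Thus the convergent series \eqref{leibniz} has a unique largest term, and its sum cannot be zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scalar}]
Let $\alpha_0=\alpha(\mu,p)$, and consider the subspace
\begin{equation}
\prod_{i=1}^n(s_i-\tau_is_0)^{\alpha_{0,i}}\cdot H_{p-e|\alpha_0|,\Omega}\subseteq H_{p,\Omega},
\end{equation}
with the convention that $H_{p'}=0$ for $p'<0$. Its dimension is $\dim H_{p-e|\alpha_0|}$. The local expression of each of its elements is divisible by $(x-\tau)^{\alpha_0}$. By Lemma \ref{cauchy}, it meets the kernel of $\mu$ trivially. The dimension of a kernel is unchanged by extension of scalars, so
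\begin{equation}
\dim\ker(\mu\colon H_p\to H_p)\leqslant\dim H_p-\dim H_{p-e|\alpha_0|}.
\end{equation}
By Lemma \ref{order}, $|\alpha_0|$ is bounded. Since $\dim H_p$ is eventually a polynomial of degree $n$, the right hand side is $O(p^{n-1})$.
\end{proof}

\section{A Uniform Dichotomy for Systems}\label{s4}

This section extends Proposition \ref{scalar} to matrices. The statement, given in \S\,\ref{s4.1}, involves only the complex numbers. We prove it in \S\,\ref{s4.2}.

\subsection{The dichotomy}\label{s4.1}

An $r\times s$ matrix $A$ with entries in $\C[\Theta_0]$ defines linear maps $A_p\colon H_p^s\to H_p^r$.

\begin{theo}\label{dich}
Let $\Theta\subset\mathbf{G}(\C)$ be finitely generated, and let $\Theta_0$ be its finite index subgroup \eqref{theta0}. Let $W$ be a finite dimensional space of $r\times s$ matrices with entries in $\C[\Theta_0]$. There is $C>0$ such that every $A\in W$ satisfies one of the following conditions:
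\begin{enumerate}
\item[(a)] $\dim\ker A_p\leqslant Cp^{n-1}$ for all $p\geqslant1$;
\item[(b)] $\liminf_{p\to\infty}\dim\ker A_p/\dim H_p\geqslant1$.
\end{enumerate}
\end{theo}

The constant is the same for all $A\in W$. So a bound $o(p^n)$ for each matrix separately, with no uniformity, improves to the bound $O(p^{n-1})$ for the whole family at once.

\subsection{Elimination}\label{s4.2}

\begin{proof}[Proof of Theorem \ref{dich}]
We regard the elements of $W$ as matrices over $\Lb$. Call $A$ \emph{singular} if $Av=0$ for some nonzero column $v\in\Lb^s$. In that case $\ker A_p$ contains the image of $v\colon H_p\to H_p^s$. By Proposition \ref{scalar}, applied to a nonzero entry of $v$, this image has dimension at least $\dim H_p-O(p^{n-1})$. Hence singular matrices satisfy (b).

We prove the following claim by induction on $\dim Z$. For every closed subvariety $Z\subseteq W$, there is a constant $C_Z$ such that every $A\in Z$ is singular or satisfies (a) with $C=C_Z$. We may assume that $Z$ is irreducible. By the induction hypothesis, it suffices to treat the complement of a proper closed subset of $Z$.

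Choose a finite extension $K/\Q_q$ such that $W$ has a basis with entries in $\Lambda_K$ and $Z$ is defined over $K$ in this basis. Put
\begin{equation}
\mathcal{R}=\Lambda_K\otimes_KK[Z].
\end{equation}
Each point $A\in Z$ defines a specialization homomorphism $\mathcal{R}\to\Lb$, written $\nu\mapsto\nu(A)$. Let $\nu\neq0$, and write $\nu=\sum_i\mu_i\otimes f_i$ with $\mu_i$ linearly independent. Then the elements $\nu(A)$ lie in a fixed finite dimensional subspace of $\Lb$, and they vanish only on a proper closed subset of $Z$.

Since $\Lb$ is a domain and $Z$ is irreducible, it follows that $\mathcal{R}$ is a domain. It is left and right Noetherian by the Hilbert basis theorem. So it satisfies the Ore conditions and has a division ring of fractions. Let $\mathbf{A}$ be the tautological matrix over $\mathcal{R}$, whose specialization at $A$ is $A$. There are two cases.

Suppose first that $\mathbf{A}$ has a nonzero kernel over the division ring. Clearing denominators on the right, we find a nonzero $v\in\mathcal{R}^s$ with $\mathbf{A}v=0$. Then $A$ is singular wherever $v(A)\neq0$.

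Otherwise, $\mathbf{A}$ has a left inverse over the division ring. Clearing denominators on the left, we find a matrix $\mathbf{B}$ over $\mathcal{R}$ and a nonzero $\nu\in\mathcal{R}$ with $\mathbf{B}\mathbf{A}=\nu\,\mathrm{Id}_s$. Therefore
\begin{equation}
\ker A_p\subseteq\big(\ker(\nu(A)\colon H_p\to H_p)\big)^s.
\end{equation}
By Proposition \ref{scalar}, condition (a) holds with a single constant wherever $\nu(A)\neq0$.

This proves the claim. The theorem is the case $Z=W$.
\end{proof}

\section{Multiplicities for Graph Vector Bundles}\label{s5}

This section proves Theorem \ref{tA}. We place all the eigenvalue equations in one finite dimensional family in \S\,\ref{s5.1}, and exclude condition (b) in \S\,\ref{s5.2}.

We use one analytic fact, taken from \cite[\S\,3.3]{Ma}. If a holomorphic isometry $g$ of $(N,L)$ acts nontrivially on $N$, then
\begin{equation}\label{trace}
\lim_{p\to\infty}\mathrm{Tr}(g|_{H_p})/\dim H_p=0.
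\end{equation}
In the setting of \eqref{su2}, this is immediate from the character formula.

\subsection{Passing to a finite cover}\label{s5.1}

The isometries $\rho(\gamma)$ act unitarily on $H_e$. We multiply the images of a free basis of $\Gamma$ by scalars of modulus one, so as to bring them into $\mathbf{G}(\C)$. This gives a factorization
\begin{equation}
\rho(\gamma)=\chi_0(\gamma)\rho_1(\gamma),
\end{equation}
where $\chi_0$ is a unitary character of $\Gamma$ and $\rho_1\colon\Gamma\to\mathbf{G}(\C)$ is again an action by isometries satisfying \textbf{[FREE]}. On $H_p$, the element $\rho(\gamma)$ acts as $\chi_0(\gamma)^p\rho_1(\gamma)$.

Apply \S\,\ref{s2} to $\Theta=\rho_1(\Gamma)$. Put $\Gamma'=\rho_1^{-1}(\Theta_0)$, and let $X'=\Gamma'\backslash\mathbb{T}_d$ be the corresponding finite cover of $X$. Choose a set $Y$ of representatives in $\mathbb{T}_d$ for the vertices of $X'$. For a unitary character $\chi$ of $\Gamma$, define a $Y\times Y$ matrix over $\C[\Theta_0]$ by
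\begin{equation}
\Delta(\chi)_{y,y'}=\sum_{\gamma\in\Gamma',\ \gamma y'\sim y}\chi(\gamma)\rho_1(\gamma).
\end{equation}
By \eqref{lap}, the operator $\Delta(\chi_0^p)_p$ is the Laplacian of the pullback of $F_p$ to $X'$. Eigensections on $X$ pull back injectively to eigensections on $X'$, so
\begin{equation}\label{pull}
\mult_p(\lambda)\leqslant\dim\ker\big(\Delta(\chi_0^p)-\lambda\big)_p.
\end{equation}
All the matrices $\Delta(\chi)-\lambda$ lie in one finite dimensional space $W$.

\subsection{Absence of atoms}\label{s5.2}

\begin{proof}[Proof of Theorem \ref{tA}]
Fix $\chi$. The operator $\Delta(\chi)_p$ on $H_p^Y$ is selfadjoint, with norm at most $d$. The $k$-th moment of its normalized eigenvalue counting measure is
\begin{equation}
\frac{1}{|Y|}\sum_{y\in Y}\sum_{\gamma\in\Gamma'}w_k(y,\gamma y)\,\chi(\gamma)\,\frac{\mathrm{Tr}(\rho_1(\gamma)|_{H_p})}{\dim H_p},
\end{equation}
where $w_k(y,y')$ is the number of walks of length $k$ from $y$ to $y'$ in $\mathbb{T}_d$. This is a finite sum. By \textbf{[FREE]} and \eqref{trace}, only $\gamma=1$ survives as $p\to\infty$. Hence the counting measures converge weakly to the spectral measure of $\mathbb{T}_d$. This is the Kesten-McKay distribution, which has no atoms. Thus, for each fixed pair $(\chi,\lambda)$,
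\begin{equation}
\dim\ker(\Delta(\chi)-\lambda)_p=o(\dim H_p).
\end{equation}

None of the matrices $\Delta(\chi)-\lambda$ satisfies condition (b) of Theorem \ref{dich}. So all of them satisfy (a), with the same constant and for every $p\geqslant1$. Taking $\chi=\chi_0^p$ and using \eqref{pull}, we obtain \eqref{main}.
\end{proof}

The regularity of $X$ was used only to exclude atoms. On an arbitrary finite connected graph, the same proof gives \eqref{main} for all $\lambda$ that are not $L^2$-eigenvalues of the universal cover.

\section{Hecke Operators}\label{s6}

This section proves Theorem \ref{tB}. We raise the level in \S\,\ref{s6.1}, so that only elements of $\Theta_0$ occur. In \S\,\ref{s6.2}, we write the eigenvalue equation in terms of cocycles.

Our reference for Hecke operators and the Eichler-Shimura isomorphism is \cite[Chapters 3, 8]{Sh}. We also use Serre's theorem, in its version with character \cite[\S\,5]{Se}. For a fixed level prime to $p_0$ and a fixed character $\chi$, the eigenvalues of the selfadjoint operator
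\begin{equation}
t=\chi(p_0)^{-1/2}p_0^{-(k-1)/2}T_{p_0}
\end{equation}
on cusp forms of weight $k$ and character $\chi$ become equidistributed, as $k\to\infty$ with $\chi(-1)=(-1)^k$, with respect to a measure without atoms.

\subsection{Raising the level}\label{s6.1}

Apply \S\,\ref{s2} to $(N,L)=(\mathbb{CP}^1,\mathcal{O}(1))$, $\mathbf{G}=\mathrm{SL}_2$, and $\Theta=\mathrm{SL}_2(\Z[1/p_0])$. Then $q\neq p_0$, and $\Theta_0$ contains all the elements of $\Theta$ that are congruent to $1$ modulo some power $q^a$, $a\geqslant1$. Put $M'=Mq^a\geqslant3$. Choose $h\geqslant1$ with $p_0^h\equiv1\bmod M'$, and let
\begin{equation}
\Sigma=\{\alpha\in\mathrm{M}_2(\Z)\mid\det\alpha=p_0^{2h},\ \alpha\equiv1\bmod M'\}.
\end{equation}
Both $\Gamma(M')$ and $p_0^{-h}\Sigma$ are contained in $\Theta_0$.

The space $S_k(\Gamma_1(M))$ is a Hecke submodule, away from $M'$, of
\begin{equation}
\mathcal{S}_k=\bigoplus_{\chi\bmod M'}S_k(\Gamma_0(M'^2),\chi).
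\end{equation}
The substitution $z\mapsto z/M'$ identifies $\mathcal{S}_k$ with $S_k(\Gamma(M'))$, and carries $T_{p_0^{2h}}$ to the Hecke operator defined by $\Sigma$. Since $\chi(p_0)^h=1$, the Hecke relations give, on each summand,
\begin{equation}\label{cheb}
T:=p_0^{-h(k-2)}T_{p_0^{2h}}=p_0^h\,U_{2h}(t/2),
\end{equation}
where $U_{2h}$ is the Chebyshev polynomial of the second kind.

Let $m_k(\lambda)$ be the multiplicity of $\lambda\in\R$ as an eigenvalue of $T$ on $\mathcal{S}_k$. By \eqref{cheb}, each eigenspace of $T_{p_0}$ in one summand lies in an eigenspace of $T$. It therefore suffices to bound $m_k(\lambda)$ uniformly for $k\geqslant3$. By \eqref{cheb} and Serre's theorem,
\begin{equation}\label{serre}
m_k(\lambda)=o(k)\quad\text{for each fixed }\lambda.
\end{equation}

\subsection{Cocycles}\label{s6.2}

\begin{proof}[Proof of Theorem \ref{tB}]
Put $p=k-2\geqslant1$, so that $H_p=\mathrm{Sym}^p(\C^2)$. The group $\Gamma(M')$ is free, with a basis $\gamma_1,\dots,\gamma_r$. A cocycle $c\colon\Gamma(M')\to H_p$ is the same thing as a tuple $(c(\gamma_i))\in H_p^r$. For each $\gamma$, the value $c(\gamma)$ is a combination of the $c(\gamma_i)$ with coefficients in $\Z[\Gamma(M')]$ that do not depend on $p$.

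Write $\Sigma=\bigsqcup_j\alpha_j\Gamma(M')$. For $\gamma\in\Gamma(M')$, write $\gamma\alpha_j=\alpha_{\gamma(j)}\delta_j(\gamma)$ with $\delta_j(\gamma)\in\Gamma(M')$. The operator $T$ acts on cocycles by
\begin{equation}
(Tc)(\gamma)=\sum_j\big(p_0^{-h}\alpha_{\gamma(j)}\big)\,c(\delta_j(\gamma)).
\end{equation}
Thus it is given by a fixed matrix over $\Z[\Theta_0]$. By the Eichler-Shimura isomorphism, $\lambda$ has multiplicity $2m_k(\lambda)$ in the parabolic cohomology of $\Gamma(M')$ with coefficients in $H_p$. The latter has codimension at most $\kappa$ in the full cohomology group, where $\kappa$ is the number of cusps.

Let $\gamma_0=\left(\begin{smallmatrix}1&M'\\0&1\end{smallmatrix}\right)$, and let $\partial v$ be the coboundary $\gamma\mapsto\gamma v-v$. Consider the system
\begin{equation}\label{system}
(T-\lambda)c=\partial v,\quad c(\gamma_0)=0,
\end{equation}
in the unknowns $(c,v)\in H_p^r\oplus H_p$. Its solution space is $\ker A(\lambda)_p$, where $A(\lambda)$ is a matrix over $\C[\Theta_0]$ that depends affinely on $\lambda$.

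The map $(c,v)\mapsto[c]$ sends the solutions to the $\lambda$-eigenspace in cohomology. Its image contains every parabolic eigenclass, since such a class has a representative with $c(\gamma_0)=0$. Its kernel has dimension at most one. Indeed, if $c=\partial v'$, then $v'$ lies in the line fixed by $\gamma_0$, and $v$ is determined by $c$ because $\partial$ is injective for $p\geqslant1$. Consequently
\begin{equation}
2m_k(\lambda)\leqslant\dim\ker A(\lambda)_p\leqslant2m_k(\lambda)+\kappa+1.
\end{equation}
By \eqref{serre}, no matrix $A(\lambda)$ satisfies condition (b) of Theorem \ref{dich}. Condition (a), with $n=1$, now bounds $m_k(\lambda)$ independently of $k$ and $\lambda$.
\end{proof}

\section{Ramanujan Vector Bundles}\label{s7}

This section proves Theorem \ref{tC} and Corollary \ref{cD}. We find the $2$-adically dominant part of $\mathsf{T}=\mathsf{T}_{p_0}$ in \S\,\ref{s7.1}, compute it in two weight bases in \S\,\ref{s7.2}, and conclude in \S\,\ref{s7.3}.

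Fix $p_0\equiv5\bmod8$ and $l\in\N$. We view $\mathcal{H}_l$ as the space of harmonic homogeneous polynomials of degree $l$. The operators $\mathsf{T}$ and the elements of $\mathfrak{O}$ are defined over $\Q$, so we may compute over $\Qb_2$, through a fixed embedding $\Qb\subset\Qb_2$. Let $v$ be the valuation with $v(2)=1$. The valuation of a matrix is the least valuation of its entries.

\subsection{The dominant term}\label{s7.1}

Let $L_1,L_2,L_3$ be the infinitesimal rotations about the coordinate axes, acting on $\mathcal{H}_l$. Write $b\cdot L=\sum_jb_jL_j$, and put
\begin{equation}
Q=L_1^4+L_2^4+L_3^4.
\end{equation}

\begin{lemma}\label{expand}
There are scalars $c_0,c_4\in\Q_2$ with $v(c_4)=6$ such that
\begin{equation}
\mathsf{T}=c_0+c_4Q+\mathcal{E},
\end{equation}
where $\mathcal{E}$ has the following property. In any basis in which $v(L_j)\geqslant-\frac12$ for all $j$, we have $v(\mathcal{E})\geqslant6$. In any basis in which $v(L_j)\geqslant-\frac13$ for all $j$, we have $v(\mathcal{E})\geqslant7$.
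\end{lemma}

\begin{proof}
Let $a=a_0+2b\in A(p_0)$ and $\beta=\ii\,|b|$, an algebraic integer. The operator $b\cdot L$ is diagonalizable, with eigenvalues $m\beta$ for $-l\leqslant m\leqslant l$. On the eigenvector indexed by $m$, the rotation $R_a$ acts by $\zeta^m$, where $\zeta=(a_0+2\beta)/(a_0-2\beta)$. Since $v(\zeta-1)\geqslant2$, we have $\zeta=\exp(\log\zeta)$ in $\Qb_2$. Moreover,
\begin{equation}
\log\zeta=4\beta u_a,\quad u_a=\sum_{j\geqslant0}\frac{(-4|b|^2)^j}{(2j+1)a_0^{2j+1}}\in\Z_2^\times.
\end{equation}
Thus $R_a=\exp(4u_a\,b\cdot L)$. The unit $u_a$ depends only on $a_0$, and $A(p_0)$ is stable under permutations and sign changes of the coordinates of $b$. In particular, the odd powers cancel, and
\begin{equation}\label{series}
\mathsf{T}=\sum_{r\text{ even}}\frac{4^r}{r!}S_r,\quad S_r=\sum_{a\in A(p_0)}u_a^r\,(b\cdot L)^r.
\end{equation}

The operator $S_0$ is a scalar. So is $S_2$, which is a multiple of $\sum_jL_j^2$. For $r=4$, the symmetries give the polynomial identity
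\begin{equation}
\sum_au_a^4(b\cdot\xi)^4=c\sum_j\xi_j^4+c'\Big(\sum_j\xi_j^2\Big)^2,\quad c=\sum_au_a^4\,(b_1^4-3b_1^2b_2^2),
\end{equation}
with $c'\in\Z_2$. Apply the symmetrization map, which is linear and sends $(b\cdot\xi)^4$ to $(b\cdot L)^4$. The image of $(\sum_j\xi_j^2)^2$ commutes with rotations, so it is a scalar. Hence $S_4-cQ$ is a scalar.

We compute $c$ modulo $4$. If $b$ has at least two nonzero coordinates, its sign changes give $4$ or $8$ equal terms in the sum defining $c$. The remaining terms come from the unique representation $p_0=a_0^2+4b_*^2$ with $a_0,b_*>0$, and they contribute $2u_a^4b_*^4$. Since $p_0\equiv5\bmod8$, the integer $b_*$ is odd. Therefore $v(c)=1$, and $c_4=4^4c/4!$ has valuation $6$.

Let $\mathcal{E}$ be the sum of the terms with $r\geqslant6$ in \eqref{series}. We have $v(4^r/r!)=r+s(r)$, where $s(r)$ is the sum of the binary digits of $r$. The terms of $S_r$ indexed by $b$ and $-b$ are equal. So if $v(L_j)\geqslant-\eta$ for all $j$, then
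\begin{equation}
v(\mathcal{E})\geqslant\min_{r\geqslant6,\ r\text{ even}}\big(1+(1-\eta)r+s(r)\big).
\end{equation}
This minimum is $6$ for $\eta=\frac12$, and $7$ for $\eta=\frac13$.
\end{proof}

\subsection{Two weight bases}\label{s7.2}

Let $(w_1,w_2,w_3)$ be an orthonormal frame of $\R^3$ with algebraic entries, and put
\begin{equation}
L_0=w_3\cdot L,\quad E=\tfrac{1}{\sqrt2}(w_1+\ii\,w_2)\cdot L,\quad F=\tfrac{1}{\sqrt2}(w_1-\ii\,w_2)\cdot L.
\end{equation}
After changing the sign of $w_2$ if necessary, the representation theory of $\mathfrak{sl}_2$ gives a basis $(e_m)_{-l\leqslant m\leqslant l}$ with
\begin{equation}\label{weights}
L_0e_m=\ii\,m\,e_m,\quad Ee_m=e_{m+1},\quad Fe_m=-\tfrac12(l+m)(l-m+1)\,e_{m-1},
\end{equation}
where $e_{l+1}=e_{-l-1}=0$. The two factors $l+m$ and $l-m+1$ have an odd sum. Hence all three matrices are integral.

\begin{lemma}\label{hess}
Let $\gamma\in\mathfrak{O}$ have order $\nu\in\{3,4\}$. Then $\mathsf{T}$ has simple spectrum on each eigenspace of $\gamma$ in $\mathcal{H}_l$.
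\end{lemma}

\begin{proof}
Take $w_3$ along the axis of $\gamma$. The eigenspaces of $\gamma$ are spanned by the $e_m$ with $m$ in a fixed class modulo $\nu$, and they are preserved by $\mathsf{T}$. We shall find an operator $\mathsf{T}'=(\mathsf{T}-c_0)/c_*$ and a basis $(e_m')$, with $e'_m$ proportional to $e_m$, such that the matrix of $\mathsf{T}'$ is integral and, modulo the maximal ideal,
\begin{equation}\label{shape}
\mathsf{T}'e_m'\equiv(\text{a unit})\cdot e_{m+\nu}'+(\text{a combination of the }e_{m'}'\text{ with }m'\leqslant m).
\end{equation}
This suffices. Indeed, an eigenvalue $\lambda'$ of $\mathsf{T}'$ is integral. Restrict $\mathsf{T}'-\lambda'$ to one eigenspace of $\gamma$, and delete the row with the least $m$ and the column with the greatest $m$. By \eqref{shape}, what remains reduces to a triangular matrix with nonzero diagonal. So the kernel has dimension at most one. Finally, $\mathsf{T}$ is diagonalizable, being selfadjoint over $\C$.

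\emph{The case $\nu=4$.} Up to conjugation in $\mathfrak{O}$, we may take the coordinate frame. Put $e_m'=e_m$. Then
\begin{equation}
L_3=L_0,\quad L_1=\frac{E+F}{\sqrt2},\quad L_2=\pm\frac{E-F}{\ii\,\sqrt2},
\end{equation}
so $v(L_j)\geqslant-\frac12$. Expanding the fourth powers gives
\begin{equation}
2Q=E^4+F^4+2L_0^4+(\text{the six words with two }E\text{'s and two }F\text{'s}).
\end{equation}
Thus $2Q$ is integral and has the shape \eqref{shape}. Take $c_*=c_4/2$, which has valuation $5$. By Lemma \ref{expand}, we have $v(\mathsf{T}'-2Q)\geqslant1$.

\emph{The case $\nu=3$.} We may take $w_3=(1,1,1)/\sqrt3$ and $(w_1+\ii\,w_2)/\sqrt2=(1,\omega,\omega^2)/\sqrt3$, where $\omega$ is a primitive cube root of unity. Then
\begin{equation}
L_j=\frac{L_0+\omega^{1-j}E+\omega^{j-1}F}{\sqrt3},\quad j=1,2,3.
\end{equation}
Put $e_m'=2^{m/3}e_m$. In this basis, $E$ is multiplied by $2^{-1/3}$ and $F$ by $2^{1/3}$, so $v(L_j)\geqslant-\frac13$.

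The operator $3Q$ is the sum of those words of length four in $L_0,E,F$ in which the numbers of $E$'s and $F$'s are congruent modulo $3$. The words with equally many $E$'s and $F$'s are diagonal and integral. Those with three $F$'s lower $m$ and are integral. By \eqref{weights}, the four words with three $E$'s and one $L_0$ together send $e_m'$ to
\begin{equation}
\tfrac12\ii\,\big(m+(m+1)+(m+2)+(m+3)\big)\,e_{m+3}'=\ii\,(2m+3)\,e_{m+3}'.
\end{equation}
Since $2m+3$ is odd, $Q$ is integral and has the shape \eqref{shape}. Take $c_*=c_4$, which has valuation $6$. By Lemma \ref{expand}, we have $v(\mathsf{T}'-Q)\geqslant1$.
\end{proof}

\subsection{Irreducibility of the eigenspaces}\label{s7.3}

\begin{proof}[Proof of Theorem \ref{tC}]
An eigenspace $V$ of $\mathsf{T}$ is a representation of $\mathfrak{O}\cong\mathfrak{S}_4$. By Lemma \ref{hess}, its restrictions to the cyclic subgroups of orders $3$ and $4$ are multiplicity free. In particular, $\dim V\leqslant3$.

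Suppose that $V$ is reducible. It cannot contain two summands of dimension one, since both would be trivial on the subgroup of order $3$. So $V$ is the sum of a character and the irreducible representation of dimension two. A $4$-cycle acts on the latter with eigenvalues $1$ and $-1$, and on the former by $1$ or $-1$. This contradicts Lemma \ref{hess} for $\nu=4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cD}]
The Hecke operators $\mathsf{T}_{p_0'}$ commute with $\mathsf{T}_{p_0}$, see \cite{LPS1}, and with $\mathfrak{O}$. By Theorem \ref{tC} and Schur's lemma, they act by scalars on each eigenspace of $\mathsf{T}_{p_0}$. This proves (1).

The units of the Hurwitz order act through the subgroup $\mathfrak{A}_4\subset\mathfrak{O}$. Each Hurwitz quaternion of norm $p_0$ is, in exactly one way, the product of an element of $A(p_0)$ and a unit. For $l\geqslant1$, Eichler's correspondence \cite{Ei} therefore identifies the $\mathfrak{A}_4$-invariants of $\mathcal{H}_l$ with $S_{2l+2}^{\mathrm{new}}(\Gamma_0(2))$, and $p_0^l\mathsf{T}_{p_0}$ with $T_{p_0}$. In an irreducible representation of $\mathfrak{S}_4$, the $\mathfrak{A}_4$-invariants have dimension at most one. This proves (2).
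\end{proof}

\section{The Large Scale Limit and Questions}\label{s8}

We show in \S\,\ref{s8.1} that multiplicities behave differently in the large scale limit, and we list open problems in \S\,\ref{s8.2}.

\subsection{Multiplicities and spin-scale duality}\label{s8.1}

The results of \cite{Ma} treat large spin and large scale in parallel. This parallel does not extend to multiplicities, and the constant in Theorem \ref{tA} must depend on the graph. Let $X_{(p_0,p_1)}$ be the Ramanujan graph of \cite{LPS2}, a connected Cayley graph of $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ over $\Z/p_1\Z$. Each of its eigenspaces with eigenvalue different from $\pm(p_0+1)$ is a nontrivial representation of $\mathrm{PSL}_2(\Z/p_1\Z)$. Its dimension is therefore at least $(p_1-1)/2$.

The arithmetic uniform QUE question of \cite[\S\,13.2]{Ma} allows the observable to depend on the graph. In that form, these multiplicities give a negative answer in the large scale limit, already for $p=0$.

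\begin{prop}
Fix $p_0$, and write $X=X_{(p_0,p_1)}$. For all large $p_1$, there are an $L^2$-normalized eigenfunction $u$ on $X$ and a function $\mathcal{Q}\colon X\to[-1,1]$ such that
\begin{equation}
\sum_{x\in X}\mathcal{Q}(x)|u(x)|^2-\frac{1}{|X|}\sum_{x\in X}\mathcal{Q}(x)\geqslant\frac12.
\end{equation}
\end{prop}

\begin{proof}
Let $f$ be a standard Gaussian vector in a real eigenspace of dimension $m\geqslant(p_1-1)/2$. By vertex transitivity, each $f(x)$ is a centered Gaussian variable of variance $m/|X|$. Hence, for a standard Gaussian variable $\xi$,
\begin{equation}
\mathbb{E}\sum_{x\in X}\Big|\frac{f(x)^2}{m}-\frac{1}{|X|}\Big|=\mathbb{E}|\xi^2-1|=\frac{4}{\sqrt{2\pi e}}>\frac12.
\end{equation}
Replacing $m$ by $\Vert f\Vert^2$ changes the left hand side by at most $\mathbb{E}\big|1-\Vert f\Vert^2/m\big|\leqslant\sqrt{2/m}$. So for large $p_1$, some $u=f/\Vert f\Vert$ satisfies $\sum_x\big||u(x)|^2-1/|X|\big|\geqslant\frac12$. Take for $\mathcal{Q}$ the sign of $|u|^2-1/|X|$.
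\end{proof}

\subsection{Questions}\label{s8.2}

\subsubsection{Dependence on the scale}

Our constant comes from compactness and Noetherian induction, and we have not estimated it. In the setting of \eqref{su2}, is the multiplicity on a finite cover $X'$ of $X$ at most $C|X'|$, with $C$ independent of both $X'$ and $p$?

\subsubsection{Level spacing}

The $q$-adic argument detects exact coincidences of eigenvalues, and says nothing about real gaps between them. It would be interesting to bound the number of eigenvalues in an interval of length $p^{-\delta}$ by $p^{1-\delta'}$, for some $\delta,\delta'>0$.

\subsubsection{QUE}

By Theorem \ref{tA}, the construction of non-equidistributed eigenstates from large eigenspaces is not available for an $\mathrm{SU}_2(\C)$ connection satisfying \textbf{[FREE]}. Does large spin QUE hold for every such connection with algebraic entries?

\end{document}
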